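# A short proof of the K property for Lorentz gases on aperiodic tilings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Treviño and Zelerowicz proved that the collision map of a finite-horizon Lorentz gas on a planar tiling space has the K property. We give a short, self-contained proof that works for every stationary ergodic configuration with uniform geometric bounds. An integration by parts shows that a set determined both by the past and by the future has bounded perimeter. Hyperbolicity then forces the perimeter to vanish. No stable or unstable manifolds are used.

## 1. Results

### Setting

A *configuration* is a nonempty family $\mathcal S$ of compact convex sets in $\mathbb R^2$ with $C^3$ boundary, called scatterers, such that for some $c>0$:

* **(H1)** The curvature satisfies $\kappa\ge c$ and $|d\kappa/dr|\le 1/c$, where $r$ is arclength.
* **(H2)** Distinct scatterers are at distance at least $c$.
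* **(H3)** Every ray leaving a scatterer meets another one within distance $1/c$.

For $S\in\mathcal S$, let $M_S$ be the set of pairs $(q,v)$ with $q\in\partial S$ and $v$ a unit vector at angle $\varphi\in(-\pi/2,\pi/2)$ from the outer normal. Put $M=\bigsqcup_S M_S$ and $dm=\cos\varphi\,dr\,d\varphi$. The collision map $F$ is defined at those points of $M$ whose next collision is not tangential.

A *stationary Lorentz gas* consists of a standard Borel probability space $(\Omega,\mu)$, a measure-preserving Borel action $\omega\mapsto\omega-x$ of $\mathbb R^2$, and configurations $\mathcal S(\omega)$. These depend measurably on $\omega$, share the constant $c$, and satisfy $\mathcal S(\omega-x)=\mathcal S(\omega)-x$. The collision space is
$$\mathcal D=\{(\omega,v):(0,v)\in M(\omega)\}.$$
The map $f$ on $\mathcal D$ follows the particle to its next collision and translates the collision point to the origin. Thus $f\pi_\omega=\pi_\omega F$, where $\pi_\omega:M(\omega)\to\mathcal D$ is $\pi_\omega(q,v)=(\omega-q,v)$.

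For $D\subset\mathcal D$ write $D_\omega=\pi_\omega^{-1}D$. The natural measure $\bar\mu$ on $\mathcal D$ is defined by
$$\int_\Omega m\big(D_\omega\cap\{q\in E\}\big)\,d\mu(\omega)=\bar\mu(D)\,\mathrm{Area}(E).\tag{1}$$
This makes sense because the left side is a locally finite, translation-invariant measure in $E\subset\mathbb R^2$. The measure $\bar\mu$ is finite and nonzero, and we normalize it when discussing entropy. As in [TZ], the *K property* means that the Pinsker algebra is trivial: every finite partition $\mathcal P$ with $h(f,\mathcal P)=0$ is trivial.

**Theorem 1** (Treviño–Zelerowicz [TZ, Theorem 1]). *Let $\mathcal T$ be a repetitive aperiodic tiling of $\mathbb R^2$ of finite local complexity. Let $\mathcal S$ be a $\mathcal T$-equivariant collection of dispersive $C^3$ scatterers of category A. Let $\mu$ be an ergodic translation-invariant probability measure on the tiling space $\Omega_{\mathcal T}$. Then $(\mathcal D,f,\bar\mu)$ has the K property.*

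Here *equivariant* means that the scatterers are placed by a rule depending only on the local pattern of tiles. *Dispersive* means positive curvature [TZ, §4]. *Category A* means disjoint closures and finite horizon.

We prove the following more general statement.

**Theorem 2.** *For every stationary Lorentz gas with $\mu$ ergodic, $f$ preserves $\bar\mu$ and has the K property.*

It follows from a zero–one law for a single configuration. Call $B\subset M$ a *box* if each $B\cap M_S$ is the product, possibly empty, of an arc of $\partial S$ and an interval of angles $\varphi$. Let $\mathcal F^+(B)$ and $\mathcal F^-(B)$ be the $m$-completed σ-algebras generated by $\{F^{-k}B\}_{k\ge0}$ and $\{F^kB\}_{k\ge0}$ respectively. They record the future and the past visits to $B$.

**Theorem 3.** *Let $B$ be a box in any configuration. If $F^nA\in\mathcal F^+(B)\cap\mathcal F^-(B)$ for all $n\in\mathbb Z$, then $A$ or $M\setminus A$ is null.*

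### Previous proofs

The periodic case is Sinai's theorem [S]; see [SC, LW, CM] for later treatments. The proof of Theorem 1 in [TZ] transfers the theory of [CM, Chapters 4–6] to the leaves of the tiling space. It uses invariant manifolds, homogeneity strips, distortion bounds, absolute continuity, growth lemmas, Sinai's fundamental theorem and Hopf chains.

For a single aperiodic configuration, Lenci [L] proved that recurrence implies ergodicity. Canestrari and Lenci [CL] recently proved that recurrence implies the K property in infinite measure. They avoid entropy, but use invariant manifolds, distortion bounds, absolute continuity and Cantor rectangles. The transfer-operator methods surveyed in [DL] also rest on homogeneity strips and growth lemmas.

### What is new

The proof below uses none of these tools, and it does not assume Sinai's theorem. That theorem, for finite horizon, is the case of Theorem 2 in which $\Omega$ is a torus. Beyond calculus, measure theory and elementary entropy inequalities, we quote only the classical fact that the two tails of a stationary finite-valued process coincide.

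To my knowledge the perimeter argument is new, as is the generality of Theorems 2 and 3, which need neither finite local complexity nor recurrence. The method is qualitative and gives no mixing rates.

Several ingredients are borrowed, and all are proved here. The vector fields of §3 are Sinai's wave fronts. Lemma 6 is a form of the div–curl identity of Murat and Tartar; its use to control translates follows an idea from conservation laws [GP], based on Varadhan's interaction identity. The direction of the singularity curves matters in §5, as it does in [SC, LW]. The three-scatterer argument ending §5 is the one used in [CM, Lemma 6.23] and [TZ].

## 2. Coordinates

Fix a configuration until §6. Constants $C$ depend only on $c$.

By (H1), the scatterers have perimeter at most $2\pi/c$. By (H2) and (H3),
$$F^k(M_S)\text{ meets at most }C(1+|k|)^2\text{ of the sets }M_{S'}.\tag{2}$$

**Lines.** Measure arclength and angles counterclockwise. Let $\theta$ be the angle of $v$, let $v^\perp$ be $v$ rotated by $\pi/2$, and let $o_S$ be the centre of mass of $S$. On $M_S$ put
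$$p=(q-o_S)\cdot v^\perp,\qquad a=(q-o_S)\cdot v .$$
The $C^2$ coordinates $(p,\theta)$ identify $M_S$ with the set of oriented lines that meet the interior of $S$. This is an open *band* in the cylinder $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$. Lengths, gradients, divergences and translations on $M_S$ refer to these coordinates.

We have $|a|\le C$. By strict convexity, the point where a line leaves $S$ is continuous on the closed band, so $a$ is uniformly continuous on $M_S$.

We also describe a tangent vector by its components
$$\xi=dq\cdot v^\perp=\cos\varphi\,dr=dp+a\,d\theta,\qquad \eta=d\theta=\kappa\,dr+d\varphi .$$
Its length is comparable to $|\xi|+|\eta|$. Moreover $dp\wedge d\theta=\xi\wedge\eta=\cos\varphi\,dr\wedge d\varphi$, so $m$ is Lebesgue measure on each band.

**Walls.** Let $\gamma:\mathbb R/2\pi\mathbb Z\to\mathbb R^2$ be $C^2$, with $|\gamma-o_S|\le C$ and $|\gamma'|\le C$. On $M_S$ consider
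$$b=(q-\gamma(\theta))\cdot v^\perp=p-(\gamma(\theta)-o_S)\cdot v^\perp .$$
This function is $C^2$, with $\partial_pb=1$ and $|\nabla b|\le C$. We call the null set $\{b=0\}$ a *wall*.

Each scatterer $S'$ within distance $1/c$ of $S$, including $S$ itself, gives two *tangency walls*. For these, $\gamma(\theta)$ is the point of $\partial S'$ with normal angle $\theta\pm\pi/2$. The two tangency walls of $S$ are the edges of the band.

Let $\tau\in[c,1/c]$ be the length of the flight from $(q,v)$. If this flight ends tangentially, then $(q,v)$ lies on a tangency wall with $\gamma(\theta)=q+\tau v$. Since $\gamma'(\theta)$ is parallel to $v$,
$$db=\xi+\tau\eta\quad\text{at such a point.}\tag{3}$$
It also follows that the open set $\operatorname{dom}F$ has full measure.

**The derivative.** Write $F=JR$, where
$$R(q,v)=(q+\tau v,-v),\qquad J(r,\varphi)=(r,-\varphi).$$
These are $C^2$ involutions of $\operatorname{dom}F$ and of $M$ respectively, and each conjugates $F$ to $F^{-1}$. Put $\ell=\cos\varphi/(2\kappa)\le 1/(2c)$. The definitions of $\xi$ and $\eta$ give
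$$DR(\xi,\eta)=(-\xi-\tau\eta,\ \eta),\qquad DJ(\xi,\eta)=(\xi,\ \xi/\ell-\eta),\tag{4}$$
and therefore
$$DF(\xi,\eta)=-\Big(\xi+\tau\eta,\ \ \eta+\frac{\xi+\tau\eta}{\ell\circ F}\Big).\tag{5}$$
The determinants are $\pm1$, so $R$, $J$ and $F$ preserve $m$. By (5),
$$DF\text{ preserves the cone }\{\xi\eta\ge0\}\text{ and multiplies }|\xi|+|\eta|\text{ there by at least }1+c.\tag{6}$$

Finally put $\|g\|=\sup_S\int_{M_S}|g|\,dm$. By (2) and the invariance of $m$,
$$\|g\circ F^k\|\le C(1+|k|)^2\|g\|,\qquad \|g\circ R\|\le C\|g\|.\tag{7}$$

## 3. Two vector fields with integrable divergence

We write $Xg$ for the derivative of $g$ along a vector field $X$. Let $\lambda=1/(1+2c^2)<1$.

**Lemma 4.** *For each $n\ge0$ there are $C^1$ vector fields $X_n$ on $\operatorname{dom}F^{-n}$ and $Y_n$ on $\operatorname{dom}F^{n+1}$ with the following properties.*

* **(a)** *In the components $(\xi,\eta)$, $X_n=(w_n,1)$ and $Y_n=(-u_n,1)$, where $0\le w_n\le C$ and $c\le u_n\le C$.*
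* **(b)** *$|DF^{-k}X_n|\le C\lambda^k$ and $|DF^kY_n|\le C\lambda^k$ for $0\le k\le n$.*
* **(c)** *$\|\operatorname{div}X_n\|\le C$ and $\|\operatorname{div}Y_n\|\le C$.*

*Proof.* Put $w_0=0$ and, for $n\ge1$,
$$s_n=(w_{n-1}+\tau)\circ F^{-1},\qquad t_n=\frac{\ell}{\ell+s_n},\qquad w_n=\frac{\ell s_n}{\ell+s_n}.$$
Then $s_n\ge c$, $0<t_n\le\lambda$ and $0\le w_n\le\ell$. By (5), the fields $X_n=(w_n,1)$ satisfy
$$X_n=-t_n\,F_*X_{n-1},\quad\text{that is,}\quad X_n(g\circ F^{-1})=-t_n\,(X_{n-1}g)\circ F^{-1}.\tag{8}$$
This proves (a) and (b) for $X_n$.

Next we bound derivatives along $X_n$. Since $0\le w_n\le\ell$,
$$X_nr=\frac{w_n}{\cos\varphi}\in\Big[0,\frac1{2\kappa}\Big],\qquad X_n\varphi=1-\kappa X_nr\in\Big[\frac12,1\Big].$$
Hence $|X_nq|\le C$ and, by (H1), $|X_n\ell|\le C$. As $\tau\circ F^{-1}=|q-q\circ F^{-1}|$, formula (8) gives $|X_n(\tau\circ F^{-1})|\le C$, and then
$$|X_ns_n|\le C+\lambda\sup|X_{n-1}w_{n-1}|.$$
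Both partial derivatives of $\ell s/(\ell+s)$ lie in $[0,1]$, so $|X_nw_n|\le|X_n\ell|+|X_ns_n|$. Since $\lambda<1$ and $w_0=0$, induction bounds $X_nw_n$ and $X_ns_n$ uniformly in $n$. Consequently
$$|X_n\log t_n|\le C/\ell .$$

Take the divergence of (8). Because $F$ preserves $m$,
$$\operatorname{div}X_n=X_n\log t_n-t_n\,(\operatorname{div}X_{n-1})\circ F^{-1}.$$
In the coordinates $(r,\varphi)$ we have $X_0=\partial_\varphi$, so $|\operatorname{div}X_0|=|\tan\varphi|\le C/\ell$. Therefore
$$|\operatorname{div}X_n|\le C\sum_{k=0}^n\lambda^k\,(1/\ell)\circ F^{-k}.$$
Now $\int_{M_S}\ell^{-1}dm=\iint2\kappa\,dr\,d\varphi=4\pi^2$. So (7) gives $\|\operatorname{div}X_n\|\le C\sum_k\lambda^k(1+k)^2\le C$.

Finally let $Y_n=R_*X_n$. By (4), property (a) holds with $u_n=w_n\circ R+\tau$. Property (b) holds because $DR$ is bounded and $F^k=RF^{-k}R$ on $\operatorname{dom}F^{n+1}$. Property (c) follows from $\operatorname{div}Y_n=(\operatorname{div}X_n)\circ R$ and (7). ∎

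We now cut these fields off to sets determined by the past or by the future. A cut made $k$ collisions away costs only $C\lambda^k(1+k)^2$.

**Lemma 5.** *Let $B$ be a box, $A\in\mathcal F^-(B)$, $S\in\mathcal S$ and $\delta>0$. There are $n\ge0$ and $G\in C_c^1(M_S\cap\operatorname{dom}F^{-n})$ with $0\le G\le1$ such that*
$$\int_{M_S}|G-1_A|\,dm<\delta,\qquad\int_{M_S}|\operatorname{div}(GX_n)|\,dm\le C .$$
*For $A\in\mathcal F^+(B)$ the same holds with $Y_n$ and $\operatorname{dom}F^{n+1}$.*

*Proof.* In each band, the sides of $B$ lie on at most four walls. For a side $\{q=q_0\}$ take $\gamma\equiv q_0$. For a side $\{\varphi=\varphi_0\}$ let $\gamma(\theta)$ be the point of the scatterer with normal angle $\theta-\varphi_0$. Together with the tangency walls, this gives at most $C$ walls $\{b_i=0\}$ per band.

Fix a smooth $\beta:\mathbb R\to[0,1]$ equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. On each band put $\chi=\prod_i\beta(b_i/\varepsilon)$. The gradient of each factor is at most $C/\varepsilon$ and is supported on a set of area at most $8\pi\varepsilon$. Thus
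$$\|\nabla\chi\|\le C,\qquad\text{and}\qquad\chi\to1\text{ a.e. as }\varepsilon\to0 .$$

The support $K$ of $\chi$ meets each band in a compact set. Near $K$, the map $F$ is $C^2$ and $1_B$ is locally constant. Define $K_0^\pm=K$ and $K_n^\pm=K\cap F^{\mp1}(K^\pm_{n-1})$. By induction and (2), these sets also meet each band in a compact set. They satisfy $K_n^-\subset\operatorname{dom}F^{-n}$ and $K_n^+\subset\operatorname{dom}F^{n+1}$.

Since $m(M_S)<\infty$, there are $n$ and a Boolean combination $A'$ of $B,FB,\dots,F^nB$ with $m((A\triangle A')\cap M_S)<\delta$. On $M_S$ put
$$G=1_{A'}\prod_{k=0}^n\chi\circ F^{-k},$$
with $G=0$ outside $\operatorname{dom}F^{-n}$. This function vanishes outside the compact set $K_n^-\cap M_S$. Near that set, $1_{A'}$ is locally constant and the other factors are $C^1$. Hence $G\in C^1_c(M_S\cap\operatorname{dom}F^{-n})$. For small $\varepsilon$, the first inequality holds by dominated convergence.

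By Lemma 4(b),
$$|\operatorname{div}(GX_n)|\le|\operatorname{div}X_n|+C\sum_{k=0}^n\lambda^k\,|\nabla\chi|\circ F^{-k}.$$
The second inequality now follows from Lemma 4(c) and (7).

For $A\in\mathcal F^+(B)$, use the sets $F^{-k}B$, the factors $\chi\circ F^k$, the set $K_n^+$ and the field $Y_n$ in the same way. ∎

## 4. The perimeter bound

For planar vectors write $P\wedge Q=P_1Q_2-P_2Q_1$.

**Lemma 6.** *Let $P,Q$ be compactly supported $C^1$ vector fields on the cylinder. For $y\in\mathbb R^2$ let $I(y)=\int P(z+y)\wedge Q(z)\,dz$. Then*
$$|\nabla I|\le\|\operatorname{div}P\|_{L^1}\|Q\|_{L^\infty}+\|P\|_{L^\infty}\|\operatorname{div}Q\|_{L^1}.$$

*Proof.* Evaluate $P$ at $z+y$ and $Q$ at $z$. Substituting $\partial_1P_1=\operatorname{div}P-\partial_2P_2$ and integrating by parts,
$$\partial_1I=\int\big(Q_2\,\partial_1P_1-Q_1\,\partial_1P_2\big)=\int\big(Q_2\operatorname{div}P+P_2\operatorname{div}Q\big).$$
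In the same way, $\partial_2I=-\int(Q_1\operatorname{div}P+P_1\operatorname{div}Q)$. ∎

**Proposition 7.** *Let $B$ be a box and $A\in\mathcal F^+(B)\cap\mathcal F^-(B)$. On each band, the distributional gradient of $1_A$ is a measure of total variation at most $C$.*

*Proof.* Fix $S$ and $\delta>0$. Apply Lemma 5 to $A\in\mathcal F^-(B)$ and to $M\setminus A\in\mathcal F^+(B)$. We obtain fields $P=GX_n$ and $Q=G'Y_{n'}$, which we extend by zero to the cylinder.

In the coordinates $(p,\theta)$ we have $X_n=(w_n-a,1)$ and $Y_{n'}=(-u_{n'}-a,1)$. Hence, wherever both sides are defined,
$$X_n(z+y)\wedge Y_{n'}(z)=w_n(z+y)+u_{n'}(z)+a(z)-a(z+y).$$
By uniform continuity of $a$, this is at least $c/2$ when $|y|$ is below a threshold depending only on $S$. For such $y$, Lemmas 5 and 6 give
$$\frac c2\int G(z+y)G'(z)\,dz\le I(y)\le I(0)+C|y|\le C\int GG'\,dz+C|y| .$$

Let $\delta\to0$. Then $G\to1_{A\cap M_S}$ and $G'\to1_{M_S\setminus A}$ in $L^1$, so $\int GG'\to0$ and
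$$m\{z\in M_S\setminus A:\ z+y\in A\cap M_S\}\le C|y| .$$
Adding the same bound for $-y$ gives
$$\int_{M_S\cap(M_S-y)}|1_A(z+y)-1_A(z)|\,dz\le C|y| .$$
Taking difference quotients, $|\int_A\partial_i\zeta\,dm|\le C\sup|\zeta|$ for all $\zeta\in C^1_c(M_S)$ and $i=1,2$. The Riesz representation theorem finishes the proof. ∎

## 5. The perimeter vanishes

Suppose that the gradient of $1_A$ is a finite measure on each band. Write
$$(\partial_\theta1_A,\,-\partial_p1_A)=T_A\,\sigma_A,$$
where $\sigma_A$ is a positive measure and $T_A$ is a Borel unit vector field. For smooth $A$ these are arclength on $\partial A$ and its unit tangent. In general they are characterized by Stokes' formula
$$\int_Ad\alpha=\int\alpha(T_A)\,d\sigma_A\tag{9}$$
for compactly supported $C^1$ one-forms $\alpha$ on $M$. We need two standard consequences.

**(i) Change of variables.** Let $A'$ be another such set. Let $\Phi:V\to V'$ be a $C^2$ diffeomorphism of open subsets of $M$, with $\Phi(A\cap V)=A'\cap V'$ up to a null set. Applying (9) to $\Phi^*\alpha$ shows that $T_{A'}\sigma_{A'}$ is, on $V'$ and up to sign, the push-forward of $(D\Phi\,T_A)\,\sigma_A$. Thus
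$$\sigma_{A'}(\Phi E)=\int_E|D\Phi\,T_A|\,d\sigma_A\qquad\text{for Borel }E\subset V,$$
and $T_{A'}\circ\Phi$ is parallel to $D\Phi\,T_A$ at $\sigma_A$-almost every point of $V$.

**(ii) Tangency.** Let $b$ be a $C^2$ function without critical points on an open set $V\subset M$. Then $db(T_A)=0$ at $\sigma_A$-almost every point of $\{b=0\}$.

To see this, take $\zeta\in C_c^1(V)$ and $\alpha=\zeta\,db/(1+b^2/\varepsilon^2)$ in (9):
$$\int_A\frac{d\zeta\wedge db}{1+b^2/\varepsilon^2}=\int\frac{\zeta\,db(T_A)}{1+b^2/\varepsilon^2}\,d\sigma_A .$$
Let $\varepsilon\to0$. The left side tends to $0$, since $m\{b=0\}=0$. The right side tends to $\int_{\{b=0\}}\zeta\,db(T_A)\,d\sigma_A$. As $\zeta$ is arbitrary, (ii) follows.

**Lemma 8.** *Suppose that $\sigma_{F^nA}(M_S)\le C$ for all $n\ge0$ and all $S$. Then $T_A$ satisfies $\xi\eta<0$ at $\sigma_A$-almost every point.*

*Proof.* Fix $S$, and let $E$ be the set of points of $M_S$ at which $T_A$ satisfies $\xi\eta\ge0$. We first show that $\sigma_A$-almost every point of $E$ has all its forward iterates defined.

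Suppose that some forward iterate of $z$ is undefined. Then for some $k\ge0$ the point $F^kz$ is defined and its flight ends tangentially. So $F^kz$ lies on a tangency wall $\{b=0\}$ for which (3) holds. Only countably many functions $b\circ F^k$ arise in this way, and each is $C^2$ without critical points on its open domain.

By (ii), for $\sigma_A$-almost every such $z$, the nonzero vector $DF^kT_A(z)$ satisfies $\xi+\tau\eta=0$, and hence $\xi\eta<0$. By the invariance of the cone in (6), $z\notin E$. This proves the claim.

Now apply (6), then (i) with $\Phi=F^n$, and then (2):
$$(1+c)^n\sigma_A(E)\le C\int_E|DF^nT_A|\,d\sigma_A\le C\,\sigma_{F^nA}(F^nM_S)\le C(1+n)^2 .$$
Letting $n\to\infty$ gives $\sigma_A(E)=0$. ∎

**Proof of Theorem 3.** By Proposition 7, Lemma 8 applies to $A$. It also applies to $JA$, because $JB$ is a box and
$$F^nJA=JF^{-n}A\in\mathcal F^-(JB)\cap\mathcal F^+(JB).$$
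So $T_A$ and $T_{JA}$ both lie in $\{\xi\eta<0\}$, almost everywhere for $\sigma_A$ and $\sigma_{JA}$ respectively. But by (4), $DJ$ maps $\{\xi\eta<0\}$ into $\{\xi\eta>0\}$. By (i) with $\Phi=J$, this forces $\sigma_A=0$.

Bands are connected, so $1_A$ equals a constant $g(S)$ almost everywhere on each $M_S$. The same argument applies to $F^{-1}A$, so $1_A\circ F$ is also almost everywhere constant on each band.

Call two scatterers *neighbours* if they are joined by a free flight that is transversal at both ends. If $S'$ is a neighbour of $S$, then $M_S\cap F^{-1}M_{S'}$ is open and nonempty. So $g(S')$ is the value of $1_A\circ F$ on $M_S$. Hence *two scatterers with a common neighbour have the same value of $g$.*

Given $S$, choose a line tangent to $S$ and to no other scatterer. Such a line exists because two disjoint convex bodies have only four common tangents. Let $S'$ and $S''$ be the first scatterers it meets on the two sides of the point of tangency.

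Shifting the line slightly away from $S$ shows that $S'$ and $S''$ are neighbours. Shifting it slightly into $S$ shows that both are neighbours of $S$. Thus $S$ and $S'$ have the common neighbour $S''$, and every neighbour $N$ of $S$ satisfies $g(N)=g(S')=g(S)$.

Finally, the interiors of any two scatterers are met by a line that is tangent to no scatterer. Consecutive scatterers along this line are neighbours. So $g$ is constant. ∎

## 6. The K property

We use the following classical fact [RS; R, §12].

> Let $f$ be an invertible measure-preserving map of a probability space and $\mathcal Q$ a finite partition. Then the tail σ-algebras $\bigcap_n\bigvee_{k\ge n}f^{-k}\mathcal Q$ and $\bigcap_n\bigvee_{k\ge n}f^{k}\mathcal Q$ coincide modulo null sets.

**Proof of Theorem 2.** By (1), a Borel set $D\subset\mathcal D$ is $\bar\mu$-null if and only if $m(D_\omega)=0$ for almost every $\omega$. In particular $f$ and $f^{-1}$ are defined almost everywhere.

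*Invariance.* The maps $F^{\pm1}$ preserve $m$ and move $q$ by at most $1/c$. Taking discs for $E$ in (1), we get
$$\rho^2\,\bar\mu(f^{\pm1}D)\le(\rho+1/c)^2\,\bar\mu(D)\qquad\text{for all }\rho>0 .$$
Letting $\rho\to\infty$ shows that $f$ preserves $\bar\mu$.

*Rectangles.* For $(\omega,v)\in\mathcal D$, let $S$ be the scatterer through the origin and $\psi\in[0,2\pi)$ the angle of its normal there. The point $(\omega,v)$ is determined by the triple $(\omega-o_S,\psi,\varphi)$. Call a set of the form
$$B=\{\omega-o_S\in W,\ \psi\in I_1,\ \varphi\in I_2\}$$
a *rectangle*, where $W\subset\Omega$ is Borel and $I_1,I_2$ are intervals. Rectangles are closed under finite intersections and generate the Borel σ-algebra of $\mathcal D$. If $B$ is a rectangle, then each $B_\omega$ is a box.

*Tails of rectangles are trivial.* Let $B$ be a rectangle, $\mathcal Q=\{B,\mathcal D\setminus B\}$, and $A$ a tail set of $\mathcal Q$. The tail is $f$-invariant. By the quoted fact, every $f^nA$ therefore belongs, modulo null sets, to both $\bigvee_{k\ge0}f^{-k}\mathcal Q$ and $\bigvee_{k\ge0}f^{k}\mathcal Q$.

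Pull these countably many relations back by $\pi_\omega$. For almost every $\omega$, the sets $A_\omega$ and $B_\omega$ satisfy the hypothesis of Theorem 3, so $A_\omega$ is null or conull. The set $\{\omega:m(A_\omega)=0\}$ is translation invariant, so it has $\mu$-measure $0$ or $1$. By (1), $A$ is conull or null.

*Conclusion.* Let $\mathcal P$ be a finite partition with $h(f,\mathcal P)=0$. Then $h(f^n,\mathcal P)\le n\,h(f,\mathcal P)=0$ for every $n\ge1$. For $\mathcal Q$ as above,
$$H\Big(\mathcal Q\,\Big|\bigvee_{k\ge n}f^{-k}\mathcal Q\Big)\le h(f^n,\mathcal Q)\le h(f^n,\mathcal P)+H(\mathcal Q\mid\mathcal P)=H(\mathcal Q\mid\mathcal P).$$
The tail of $\mathcal Q$ is trivial, so the left side tends to $H(\mathcal Q)$ by reverse martingale convergence. Hence $\mathcal P$ is independent of every rectangle. It is then independent of the whole Borel σ-algebra, and in particular of itself. So $\mathcal P$ is trivial. ∎

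**Proof of Theorem 1.** The local rule defining $\mathcal S$ assigns scatterers $\mathcal S(\omega)$ to every $\omega\in\Omega_{\mathcal T}$, measurably and equivariantly. Every bounded part of $\mathcal S(\omega)$ is a translate of a part of $\mathcal S$.

By finite local complexity there are, up to translation, finitely many scatterers $S_i$ and finitely many pairs of scatterers within any given distance. Positive curvature and $C^3$ smoothness therefore give (H1), disjointness gives (H2), and finite horizon gives (H3), with one constant for all $\omega$. So we have a stationary Lorentz gas. Its space $\mathcal D$ and map $f$ are those of [TZ], apart from the null set of tangential collisions.

It remains to identify the measure. Locally $\mu=\mathrm{Leb}\times\nu$, where $\nu$ is the transverse measure. Let $W$ be a Borel set of tilings having a copy of $S_i$ centred at the origin. The expected number per unit area of scatterers $S$ with $\omega-o_S\in W$ is then $\nu(W)$. By (1), $\bar\mu(W\times Z)=\nu(W)\,m(Z)$ for Borel $Z\subset M_{S_i}$. Thus $d\bar\mu=\cos\varphi\,dr\,d\nu\,d\varphi$, which is the measure of [TZ], and Theorem 2 applies. ∎
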